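# Separating spheres, flat closing, and abelian splittings of CAT(0) groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ act geometrically on a proper CAT(0) space $X$. Suppose that a round $(n-1)$-sphere of the Tits boundary separates the visual boundary, or that an $n$-flat coarsely separates $X$. We prove that $G$ splits over a virtually abelian subgroup of rank at most $n$, or is virtually the product of a surface group and $\mathbb Z^j$ with $j\le n-1$. The converse also holds. This proves the $\mathbb Z^2$-splitting conjecture of Papasoglu and Swenson for geodesic circles, and its analogue in every dimension. It also gives flat closing in codimension one for CAT(0) Poincaré duality groups, and the quasi-isometry invariance of abelian splittings among CAT(0) groups, apart from those virtual products.

## 1. Introduction

Throughout, $G$ acts properly and cocompactly by isometries on a proper CAT(0) space $X$. The boundary $\partial X$ has the cone topology unless we use the prefix "Tits". We write $\angle$ for the angular metric and $d_T$ for the Tits metric.

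A *round $d$-sphere* is a subset of $(\partial X,\angle)$ isometric to the unit sphere $\mathbb S^d$. The round $(-1)$-sphere is empty. A set $W$ *coarsely separates* a space if the complement of some $R$-neighbourhood of $W$ has two components containing points arbitrarily far from $W$.

**Theorem A.** *For every $n\ge0$ the following are equivalent.*

1. *$\partial X$ is separated by a round sphere of dimension at most $n-1$.*
2. *$X$ is coarsely separated by a flat of dimension at most $n$.*
3. *$G$ is coarsely separated by a free abelian subgroup of rank at most $n$.*
4. *$G$ splits over a virtually abelian subgroup of rank at most $n$, or $G$ is virtually $\pi_1\Sigma\times\mathbb Z^j$, where $\Sigma$ is a closed aspherical surface and $j\le n-1$.*

The sphere need not bound a flat, and the flat need not be periodic. We do not assume that $\partial X$ is locally connected, that $X$ is geodesically complete, or that $G$ is torsion-free.

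**Corollary B.** *Suppose that $G$ is one-ended, that $\partial X$ has no finite cut, and that a closed Tits geodesic of length $2\pi$ separates $\partial X$. Then $G$ is virtually $\pi_1\Sigma\times\mathbb Z$, or $G$ splits over a virtually $\mathbb Z^2$ subgroup.*

**Corollary C.** *Let $G$ be a Poincaré duality group of dimension $n+1$, for instance the fundamental group of a closed locally CAT(0) $(n+1)$-manifold. If $X$ contains an $n$-flat, then $G$ contains $\mathbb Z^n$.*

**Theorem D.** *Let $G'$ be a finitely generated group quasi-isometric to $G$. If $G'$ is coarsely separated by an undistorted subgroup $\mathbb Z^n$, then (1)–(4) hold for $G$. In particular, for each $n$, property (4) is a quasi-isometry invariant among CAT(0) groups.*

### Previous results

Theorem A for $n=0$ is Stallings' theorem. For $n=1$ it is due to Bowditch [Bo] for hyperbolic groups and to Papasoglu–Swenson [PS1] for CAT(0) groups. Papasoglu and Swenson extended their result to finite cuts in [PS2]. There they conjectured the conclusion of Corollary B for circles of Tits length $2\pi$ (Conjecture 1.2) and proposed analogues for $\mathbb Z^n$.

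Corollary C was proved by Schroeder [Sch] for smooth Riemannian manifolds and by Kapovich–Kleiner [KK2] for $n=2$. Martelli [Mar] has announced a counterexample to flat closing for general CAT(0) groups.

Quasi-isometry invariance of splittings over two-ended groups is due to Papasoglu [P]. For $\mathbb Z^n$ with $n\ge2$, Margolis [M] proved invariance for general groups under additional hypotheses, such as coarse separation into three components together with acyclicity at infinity. Bensaid–Genevois–Tessera [BGT1, BGT2] characterize abelian splittings by coarse separation for hyperbolic groups and right-angled Artin groups. They ask whether a separating quasiflat forces a virtual abelian splitting in general.

We do not treat non-geodesic closed curves of length $2\pi$, which the wording of Conjecture 1.2 also allows. Nor do we prove Conjecture 1.1 of [PS2], on arbitrary arcs.

### Outline

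The main implication is (1)⇒(3). We remove the Euclidean factor and encode separations of the boundary as subsets of a dense orbit (§§3–4). We then group crossing separations into *nodes*.

If nodes accumulate, their limits form a nested family, and we obtain either a periodic wall or a stable action on an $\mathbb R$-tree (§5). If they do not accumulate, the stabilizer of a node is cocompact on its walls, and we find the separating abelian subgroup inside that stabilizer (§§6–7).

## 2. Tools

A subset of a boundary is *convex* if it contains the Tits geodesic between any two of its points at distance less than $\pi$. We use the following facts.

**(F1)** The metrics $\angle$ and $d_T$ are lower semicontinuous. The Tits boundary is complete and CAT(1), and its Euclidean cone is CAT(0) [BH, II.9]. For a proper cocompact space, the Tits boundary has finite dimension $r$ and contains a round $r$-sphere [Kl, Theorem C]. Every boundary point has an antipode in such a sphere [BL, Lemma 3.1].

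**(F2)** An unbounded CAT(0) space with a geometric action has almost extendable geodesics: for all $x,x'$, some ray from $x$ passes uniformly close to $x'$ [GO].

**(F3)** Elements of $G$ are semisimple. Virtually abelian subgroups act cocompactly on flats and satisfy the ascending chain condition [BH, II.6–7]. Amenable subgroups are virtually abelian [AB].

**(F4)** ($\pi$-convergence [PS1].) Let $g_j$ be isometries of a proper CAT(0) space with $g_jy\to p$ and $g_j^{-1}y\to q$. If boundary points satisfy $x_j\to x$ and $g_jx_j\to x'$, then
$$\angle(x,q)+\angle(x',p)\le\pi .$$
This needs no discreteness. For any points $z,z'$ of the space, the two finite angles of the triangle $(z,g_j^{-1}z',x_j)$ sum to at most $\pi$, and they converge to $\angle_z(x,q)$ and $\angle_{z'}(x',p)$.

Call a boundary point *isolated* if it is at angle $\pi$ from every other point. An axial isometry $b$ has *rank one* if its axis bounds no flat half-plane. Its endpoints $b^\pm$ are then isolated [Ba, III.3]. By (F4), $b^i\to b^+$ uniformly on compact sets missing $b^-$.

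We identify $G$ with a Cayley graph. For $H\le G$, a set $W\subset G$ is *$H$-finite* if it is a nonempty finite union of cosets $Hg$. The components $B$ of $G\setminus W$ then form finitely many $H$-orbits. The stabilizer $H_B$ has finitely many orbits on the *frontier* of $B$, meaning the vertices of $B$ adjacent to $W$. Call $B$ *deep* if it contains points arbitrarily far from $W$. If there are at least two deep components, the stabilizer of each coarsely separates $G$.

In this section $X=\mathbb R^k\times Y$ is any $G$-invariant splitting, with $k=0$ allowed. Property (F2) passes to $Y$ when $Y$ is unbounded. For $A\subset G$, let $\Lambda(A)\subset\partial Y$ be the set of accumulation points of $Ay_0$, where $y_0\in Y$.

**Lemma 2.1.** *Let $H\le G$ be finitely generated.*

(a) *$H$ preserves a closed convex subset $C=F\times Y_1$ of $Y$ and its splitting. Here $F$ is a flat, and $H$ acts minimally on $Y_1$ with no Tits-precompact orbit in $\partial Y_1$. In particular, every point of $\partial C$ with Tits-precompact orbit lies in $\partial F$.*

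(b) *If $H$ fixes $\xi\in\partial Y$, then $\xi$ is an endpoint of a line in $Y$ with $H$-invariant parallel set.*

*Proof.* Let $X_r$ be the convex set of points moved at most $r$ by each generator of $H$. The centralizer of $H$ acts cocompactly on $X_r$, by the standard argument of Ruane and Swenson: elements bringing points of $X_r$ into a fixed compact set conjugate the generating tuple to only finitely many tuples. The centralizer is therefore also cocompact on the analogous sets $Y_r$.

(b) A ray to $\xi$ lies in some $X_r$. By (F2), $X_r$ contains a line ending at $\xi$. Its $H$-translates are parallel to it.

(a) Choose a flat $F_0$ of maximal dimension among those contained in some $Y_r$. Its parallel set $F_0\times Y'$ is $H$-invariant. An $H$-fixed point of $\partial Y'$ would give a larger half-flat in some $Y_r$, and hence a larger flat by cocompactness. So there is no such point, and $Y'$ contains a minimal nonempty closed convex invariant subset [CM, §4]. Write this subset as $F'\times Y_1$, where $F'$ is flat and $Y_1$ has no Euclidean factor. Put $F=F_0\times F'$.

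The closure of a Tits-precompact orbit in $\partial Y_1$ carries an invariant probability measure. Averaging Busemann functions gives a convex function $f$ on $Y_1$ with $f\circ h=f+\chi(h)$ for constants $\chi(h)$. If $\chi\ne0$, the sublevel sets of $f$ determine an $H$-fixed boundary point [CM, Proposition 3.2]. If $\chi=0$, then $f$ is constant by minimality, so some Busemann function is affine. This gives a Euclidean factor or a fixed boundary point [AB, Theorem 1.6 and Lemma 1.7]. Each outcome is a contradiction. ∎

**Lemma 2.2.** *If $P\subset G$ is a finitely generated semigroup and $\Lambda(P)$ is Tits-precompact, then the group $\langle P\rangle$ is virtually abelian.*

*Proof.* The limit set $L$ of $P$ in $\partial X$ lies in $\partial\mathbb R^k*\Lambda(P)$, so it is Tits-compact. Each element of $P$ maps $L$ isometrically into itself, hence onto itself.

Apply Lemma 2.1 to $\langle P\rangle$ acting on $X$. We obtain $F\times Y_1$ with $L\subset\partial F$. Let $P_r$ be the set of products of at most $r$ generators. Its elements have displacement $O(r)$ in $F$ and $o(r)$ in $Y_1$. Thus $|P_r|=e^{o(r)}$, and a subsequence of $(P_r)$ is a Følner sequence for $\langle P\rangle$. Apply (F3). ∎

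The last assertion of the next lemma is essentially in [PS2, §7].

**Lemma 2.3.** *Let $H$ act by semisimple isometries on a proper CAT(0) space with boundary $U\sqcup K\sqcup V$. Assume that the three sets are nonempty, that $U,V$ are open, and that $K$ is Tits-compact. Suppose that some element maps $U\cup K$ or $V\cup K$ into $U$, and that some element maps one of them into $V$.*

*Then some $b\in H$ satisfies $b(U\cup K)\subset U$. Any such $b$ has rank one, with $b^+\in U$ and $b^-\in V$.*

*Proof.* If $h(V\cup K)\subset V$ for some $h$, take $b=h^{-1}$. If $h(V\cup K)\subset U$ and $h'(U\cup K)\subset V$, take $b=hh'$. In the remaining case $b$ is given.

A sequence of positive powers of an elliptic isometry converges to the identity. Since $b^iK\subset b(U\cup K)\subset U$ for $i\ge1$, the element $b$ is therefore axial.

A Tits path from $K$ to $b^iK$ crosses all intermediate translates, so $d_T(K,b^iK)\ge i\,d_T(K,bK)\to\infty$. Hence the fixed points $b^\pm$ are at infinite Tits distance from $K$. By (F4), $b^{\pm i}K\to b^\pm$, so $b^+\in U$ and $b^-\in V$. Thus $d_T(b^+,b^-)=\infty$, and $b$ has rank one. ∎

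The following lemma converts a periodic separation of $\partial Y_1$ into a coarse separation of $G$.

**Lemma 2.4.** *Let $H$ and $F\times Y_1$ be as in Lemma 2.1(a), and let $W$ be $H$-finite. Suppose that each deep component $B$ of $G\setminus W$ is equivariantly assigned a set $L_B\subset\partial Y_1$ with at least two points. Let $\partial Y_1=P\cup Q$ with $P,Q$ closed, and let $A\le H$ be the subgroup preserving both. Assume:*

(i) *each $L_B$ is contained in exactly one of $P,Q$;*

(ii) *the limit set of $H$ in $\partial Y_1$ meets both $P\setminus Q$ and $Q\setminus P$;*

(iii) *$A$ contains all elements of $H$ sufficiently close to the identity in $\operatorname{Isom}(Y_1)$;*

(iv) *$P\cap Q$ is empty, or is the pair of endpoints of some $b\in A$ of rank one on $Y_1$.*

*Then $A$ coarsely separates $G$, and $\Lambda(A)\subset\partial F*(P\cap Q)$.*

*Proof.* Fix a metric for the cone topology on $\partial Y_1$, which is an infinite set. Choose $r$ so that every vertex outside the deep components is within $r$ of $H$.

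For $\eta>0$, label $h\in H$ by $P$ if $\operatorname{diam}h^{-1}Q<\eta$, and by $Q$ if $\operatorname{diam}h^{-1}P<\eta$. Label each deep component by the set containing $L_B$. Only finitely many elements and components lie within $2r+1$ of the identity. So for small $\eta$ the labels are unambiguous, and a labelled $h$ agrees with every labelled element and deep component within $2r+1$ of it. We may also assume that the set $J$ of unlabelled elements contains $1$. This set is $A$-invariant.

Suppose that $h_jy\to p\in P\setminus Q$ and $h_j^{-1}y\to q$, where $y\in Y_1$. By (iv), no Tits path joins $p$ to $Q$. By (F4), $h_j^{-1}Q$ shrinks to $q$, so $h_j$ is eventually labelled $P$. The same holds with $P,Q$ exchanged. Thus $Jy$ accumulates only in $P\cap Q$.

If $P\cap Q=\emptyset$, then $Jy$ is bounded. Otherwise $Jy$ lies within bounded distance of the axis of $b$: if it did not, translating by powers of $b$ would produce a limit point at angle at least $\pi/2$ from both $b^\pm$. Since $Y_1$ is proper, (iii) now shows that $J$ is $A$-finite. The inclusion $A\subset J$ gives the assertion about $\Lambda(A)$.

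Give each remaining vertex the label, if any, of a nearest element of $H$. Unlabelled vertices lie near $A$, and adjacent labelled vertices agree. By (ii), both labels occur arbitrarily far from $A$. ∎

## 3. Reductions

In §§3–7 we prove (1)⇒(3). Take $n$ minimal such that a round $(n-1)$-sphere separates $\partial X$. Call a subgroup *small* if it is virtually abelian of rank at most $n$. Our goal is:

$$(\star)\qquad G\text{ is coarsely separated by a small subgroup.}$$

If $G$ is virtually abelian, then $\partial X$ is a round $n$-sphere and $(\star)$ is clear. Assume from now on that $G$ is not virtually abelian. By Lemma 2.1 we may replace $X$ by an invariant convex subset $\mathbb R^k\times Y$, where $G$ acts minimally on $Y$ and has no Tits-precompact orbit in
$$Z:=\partial Y\ne\emptyset .$$

**Lemma 3.1.** *Tits-compact subsets of $Z$ are nowhere dense.*

*Proof.* Suppose that a Tits-compact set $K$ is a neighbourhood of the endpoint of a ray $c$. There is $\varepsilon>0$ such that, for large $t$, every ray from $c(0)$ passing within $2\varepsilon t$ of $c(t)$ ends in $K$.

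Fix $\delta\in(0,\varepsilon)$. By (F2) and compactness of $K$, the ball $B(c(t),\varepsilon t)$ is covered by boundedly many balls of radius $\delta t$ as $t\to\infty$. The same then holds for balls of radius $\varepsilon t$ in $X$. So $G$ has subexponential growth, contradicting (F3). ∎

The separating sphere contains $\partial\mathbb R^k$. Indeed, suppose that it omits $e\in\partial\mathbb R^k$. Its part outside $\partial\mathbb R^k$ projects to a countable union of Tits-compact subsets of $Z$, which is meagre. The fibres over the other points of $Z$, together with $e$, form a dense connected subset of its complement. This is impossible.

The sphere is therefore $\partial\mathbb R^k*S$, where $S\subset Z$ is a round $d$-sphere separating $Z$ and
$$n=k+d+1.$$
No round sphere of smaller dimension separates $Z$.

We will use the following criterion repeatedly.

**Smallness criterion.** *A subgroup is small if each of its finite subsets, after inverting some elements, generates a semigroup whose limit set embeds isometrically in $\mathbb S^d$.*

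Indeed, Lemma 2.2 and the chain condition show that the subgroup is virtually abelian. The semigroup generated by a basis of $\mathbb Z^m$ has a spherical $(m-1)$-simplex as its limit set in $\partial X$, so $m-1\le k+d$.

Note also that if $A$ is virtually abelian of rank $m$, then $\Lambda(A)$ is a round sphere of dimension at least $m-k-1$.

If $d=-1$, apply Lemma 2.4 to a clopen partition of $Z$, with $H=W=G$. This gives $(\star)$. Henceforth $d\ge0$, so **$Z$ is connected**. Write $Z\setminus S=U\sqcup V$, with $U,V$ nonempty and open.

**Lemma 3.2.** *Some $b\in G$ has rank one on $Y$, with $b^+\in U$ and $b^-\in V$. Every finite set of isolated points of $Z$ can be moved by $G$ into any nonempty open set.*

*Proof.* We first prove a metric form of Neumann's lemma:

*If $\Gamma,\Gamma'\subset Z$ are Tits-compact, then $g\Gamma\cap\Gamma'=\emptyset$ for some $g\in G$.*

The $1$-Lipschitz maps $(\Gamma,\angle)\to(Z,\angle)$ form a compact $G$-space under pointwise convergence in the cone topology. Let $\mathcal M$ be a minimal closed invariant subset of the closure of $\{g|_\Gamma\}$. If the claim fails, every $\phi\in\mathcal M$ has image meeting $\Gamma'$.

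Let $x,x'$ range over finite $\varepsilon$-nets of $\Gamma,\Gamma'$. The closed sets $\{\phi:\angle(\phi x,x')\le2\varepsilon\}$ cover $\mathcal M$, so one has interior. Finitely many translates of it cover $\mathcal M$. For the corresponding $x$, the invariant set $\{\phi x:\phi\in\mathcal M\}$ is covered by finitely many $2\varepsilon$-balls. Letting $\varepsilon\to0$ and taking a limit of these points $x$ gives a totally bounded invariant set. This contradiction proves the claim.

Next we show that $Z$ has infinite Tits diameter. Suppose not. Choose a connected Tits-compact set $\Gamma$ containing $S$ and a top-dimensional round sphere. Take $p\in U\setminus\Gamma$ and a sequence with
$$g_jy_0\to p,\qquad g_j^{-1}y_0\to q,\qquad g_j^{-1}|_\Gamma\to\phi .$$
Choose $g$ with $g\Gamma\cap\phi(\Gamma)=\emptyset$. For large $j$, the set $g_jg\Gamma$ misses $\Gamma$. It meets $U$ by (F4), since $g\Gamma$ contains an antipode of $q$. So $h=g_jg$ maps $\Gamma$ into $U\setminus\Gamma$.

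The connected set $\Gamma$ lies in $h(U\setminus\Gamma)$ or in $h(V\setminus\Gamma)$, say the latter. Then $h(U\cup\Gamma)\cap(V\cup\Gamma)$ is clopen, hence empty. Thus $h(U\cup\Gamma)\subset U\setminus\Gamma$. Repeat the argument with $p\in V\setminus\Gamma$. Lemma 2.3 with $K=\Gamma$ now gives isolated points, a contradiction.

Suppose that $G$ contains no rank one element, and keep sequences $g_jy_0\to p$, $g_j^{-1}y_0\to q$. If $d_T(gp,q)>\pi$, then $gg_j$ has rank one for large $j$ [Ba, Lemmas III.3.1–2]. So $\overline{Gp}$ lies in the closed Tits $\pi$-ball about $q$. Since $\Lambda(G)=Z$ and $Gp$ has more than one point, (F4) puts every point of $Z$ within Tits distance $\pi$ of $\overline{Gp}$. This contradicts infinite diameter.

Now let $F$ be a finite set of isolated points, and choose $p$ in a given open set. The orbit of $q$ is infinite, so $q\notin gF$ for some $g$. Then $g_jgF\to p$. This proves the second assertion. In particular, there are rank one elements with both endpoints in $U$, and others with both endpoints in $V$. Their powers satisfy the hypotheses of Lemma 2.3 with $K=S$. ∎

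**Lemma 3.3.** *There is a dense orbit $D\subset Z$, disjoint from all translates of $S$, whose points are isolated and have arbitrarily small connected closed neighbourhoods.*

*Proof.* Since $Z$ is a continuum, every component of $U\cup S$ meets $S$. So there are at most two components. The one containing $b^+$ is a neighbourhood of $b^+$ missing $b^-$, and its images under $b^i$ shrink to $b^+$.

Fix a metric $\rho$ for the cone topology. Consider the points $x$ that have a connected closed neighbourhood of diameter less than $\varepsilon$ and satisfy $d_T(x,y)>\pi$ whenever $\rho(x,y)\ge\varepsilon$. They form an open set containing the dense orbit $Gb^+$. Baire's theorem and Lemma 3.1 give a point lying in all these sets and in no translate of $S$. Let $D$ be its orbit. ∎

## 4. Cuts and walls

For $u\subset D$, put $u^c=D\setminus u$ and $\partial u=\bar u\cap\overline{u^c}$. We call $u,u^c$ the *sides* of $u$. We have
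$$\partial(u\cap v)\subset(\partial u\cap\bar v)\cup(\partial v\cap\bar u).\tag{4.1}$$
The *corners* of $u,v$ are the four intersections of a side of $u$ with a side of $v$. The sets *cross* if all corners are nonempty, and are *nested* otherwise. Crossing is an open condition in $2^D\times2^D$.

A *round cut* is a nonempty proper subset $u\subset D$ such that $\partial u$ lies in a translate of $S$. For example, $U\cap D$ is one. Let $K(u)$ be the closed convex hull of $\partial u$, and set
$$u^+=\bar u\cup K(u),\qquad u^-=\overline{u^c}\cup K(u).$$
These closed sets cover $Z$ and intersect in $K(u)\neq\emptyset$. Say that $u$ *splits* a set if that set lies in neither $u^+$ nor $u^-$.

A closed convex subset of a sphere with disconnected complement is a great hypersphere. So if $u$ splits a translate $S'$ of $S$, then $K(u)\cap S'$ is a great hypersphere and the sets $S'\cap u^\pm$ are its two hemispheres. In all cases,
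$$S'\cap u^+\text{ and }S'\cap u^-\text{ are convex.}\tag{4.2}$$

Let $\Omega$ consist of the limits in $2^D$ of round cuts that have at least three points on each side.

**Lemma 4.1.** *Each side of each $u\in\Omega$ contains $D\cap O$ for some nonempty open set $O$.*

*Proof.* Let $u_j\to u$ with $\partial u_j\subset g_jS$. Pass to a Hausdorff limit $S_\infty$ of the sets $g_jS$ in the cone topology. By lower semicontinuity, $S_\infty$ contains at most two isolated points. So there is $s\in u\setminus S_\infty$. A small connected neighbourhood of $s$ eventually misses $\partial u_j$, and all its points in $D$ belong to $u$. The same applies to $u^c$. ∎

Fix a five-element set $F_0\subset D$. For $u\in\Omega$ put
$$u^\flat=\{g\in G:|gF_0\cap u|\ge3\}.$$
This construction commutes with $G$ and with complements. By Lemmas 3.2 and 4.1, both sides of $u^\flat$ contain arbitrarily large balls.

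The *wall* $W(u)$ is the set of vertices adjacent to the opposite side of $u^\flat$. The set
$$\Omega_1=\{u\in\Omega:1\in W(u)\}$$
is compact and open, and it meets every orbit. Also $g\in W(u)$ if and only if $g^{-1}u\in\Omega_1$.

Since points of $D$ are isolated, (F4) gives the following.

**Limit rule.** *If every element of $A\subset G$ sends at least two points of a fixed finite subset of $D$ into $u$, then $\Lambda(A)\subset\bar u$. In particular, $\Lambda(u^\flat)\subset\bar u$ and $\Lambda(W(u))\subset\partial u$.*

## 5. Nested families

**Proposition 5.1.** *Let $\mathcal L\subset\Omega$ be nonempty, closed, pairwise nested, and invariant under $G$ and complementation. Suppose:*

(A) *whenever $u_0\subsetneq u\subsetneq u_1$ in $\mathcal L$, the set $\bar u_0\cap\overline{u_1^c}$ lies in a proper closed convex subset of a translate of $S$;*

(B) *the stabilizer of each member of $\mathcal L$ is small.*

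*Then $(\star)$ holds.*

*Proof.* Let $\hat G=G\times\mathbb Z/2$, the second factor acting by complementation. Compactness of $\Omega_1$ gives a minimal nonempty closed $\hat G$-invariant set $M\subset\mathcal L$.

If $M$ has a topologically isolated point, it is discrete and $M\cap\Omega_1$ is finite. For $u\in M$, the wall $W(u)$ is then $\operatorname{Stab}(u)$-finite. So $\operatorname{Stab}(u)$ coarsely separates $G$, and (B) applies.

Assume now that $M$ is perfect. We construct a transverse measure by Haar's method; compare Levitt [L].

*Blocks.* For $u\subset u'$ in $M$, the interval $[u,u']=\{v\in M:u\subset v\subset u'\}$ is compact and totally ordered. Call it a *block* if it is open. Prescribing finitely many points on each side, at least three on each, defines a block or the empty set. Thus blocks form a basis. They are permuted by $\hat G$, and every compact open set is a finite disjoint union of blocks.

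For blocks $I,J$, let $(I:J)$ be the supremum of the number of disjoint $\hat G$-translates of $J$ in $I$. If $I$ is partitioned into blocks $I_1,\dots,I_r$, then
$$\sum(I_i:J)\le(I:J)\le\sum(I_i:J)+r-1.\tag{5.1}$$
By minimality, we can choose the partition so that each $I_i$ has a translate inside any prescribed block.

Suppose that $(I:J)=\infty$. Then every block contains a translate of $J=[u_0,u_1]$. Choose $b_1,b_2$ mapping $J$ into disjoint sub-blocks of $J$. After squaring, they belong to $G$. They generate a free semigroup, and their inverses map $u_0$ into $u_0$ and $u_1^c$ into $u_1^c$. The limit rule and (A) now contradict Lemma 2.2. So $(I:J)$ is finite.

*The measure.* Fix a block $I_0$ and let blocks $J_j$ shrink to a point. Orbits are dense and $M$ is perfect, so $(I:J_j)\to\infty$ for every $I$. By (5.1) and minimality, the ratios $(I:J_j)/(I_0:J_j)$ are eventually bounded above and away from zero. Their ultralimits are finitely additive and $\hat G$-invariant. They define an invariant Radon measure $\mu$ of full support. It has no atoms, since every orbit meets a block infinitely often.

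*The tree.* Given $u,v\in M$, choose their sides so that $u\subset v$, and define their distance to be $\mu[u,v]$. Each $w\in M$ divides the other members according to whether they have a side in $w$ or in $w^c$. Our distance is half the measure of the set of $w$ dividing $u$ from $v$. These divisions are nested, so the distance is a pseudometric satisfying the four-point condition. Since $\mu$ has no atoms, intervals map onto geodesics. The metric quotient is therefore an $\mathbb R$-tree $T$.

By Lemmas 3.2 and 4.1, powers of suitable rank one elements map $u$ strictly into $u^c$ and $u^c$ strictly into $u$. Their product $g$ satisfies $gu\subsetneq u$. The interval $[g^2u,u]$ is a neighbourhood of $gu$, so it has positive measure. Hence $g$ has unbounded orbits on $T$.

Let $E$ fix an arc of $T$. In an interval representing the arc, all but countably many members are accumulated from both sides. Such a member is, up to complementation, the only representative of its point of $T$. An element preserving two distinct nested partitions preserves their unique empty corner, and so preserves their sides. Thus $E$ fixes a chain $u_0\subsetneq u\subsetneq u_1$.

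By the limit rule and (A), $E$ is virtually abelian, and the sphere $\Lambda(E)$ has dimension at most $d-1$. So $E$ has rank at most $n-1$. The chain condition makes the action stable.

We apply the Rips–Bestvina–Feighn theorem [BF, Theorem 9.5] to the minimal subtree. It states that a finitely presented group with a nontrivial minimal stable action on an $\mathbb R$-tree splits over an $E$-by-cyclic subgroup, with $E$ fixing an arc, unless the tree is a line. A line would make $G$ amenable. So $G$ splits over such a subgroup, which is small by (F3). An edge group of a splitting coarsely separates. ∎

A *system of nodes* is a $G$-set whose elements $N$ are equivariantly assigned decreasing families $N^1\supset N^2\supset\cdots$ of round cuts. The families are closed under complements and satisfy:

**(N1)** For $N\ne N'$ and all large $j$, the families $N^j,N'^j$ are disjoint. Moreover, each $w\in N'^j$ has a side containing a side of every member of $N^j$.

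**(N2)** There is no chain $w_1\subsetneq\dots\subsetneq w_4$ from four distinct nodes such that all $K(w_i)$ equal the same translate of $S$.

Put $\bar N=\Omega\cap\bigcap_j\overline{N^j}$.

**Proposition 5.2.** *If $\bar N$ meets $\Omega_1$ for infinitely many nodes $N$, then $(\star)$ holds.*

*Proof.* Let $\mathcal L$ consist of those $u\in\Omega$ each of whose neighbourhoods meets $\bar N$ for infinitely many $N$. It is nonempty, closed and invariant. By (N1) and openness of crossing, its members are nested with each other and with the members of every $\bar N$. We verify (A) and (B).

Both use the following construction. Let $\mathcal U$ be an open neighbourhood of $u\in\mathcal L$ prescribing at least one point on each side. Choose $v_i\in\bar N_i\cap\mathcal U$ in distinct nodes $N_1,\dots,N_r$. Take $j$ large, and choose $w_i\in N_i^j\cap\mathcal U$. After relabelling, $w_1\subsetneq\dots\subsetneq w_r$. By (N1), $w_2$ contains a side of every member of $N_1^j$, and hence a side of $v_1$. The same reasoning applies at the other end. Therefore
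$$v_1\subset w_2,\qquad w_{r-1}\subset v_r.$$

(A) Given $u_0\subsetneq u\subsetneq u_1$, take $r=6$ and $\mathcal U$ so small that all $v_i$ lie between $u_0$ and $u_1$. Then
$$\bar u_0\cap\overline{u_1^c}\subset K(w_2)\cap\dots\cap K(w_5).$$
This is a proper convex subset of a translate of $S$, by (N2).

(B) Let $b_1,\dots,b_m$ fix $u$. After replacing $u$ by $u^c$ if necessary, we can always choose $v_i\subset u$. Take $r=3$. Choose $\mathcal U$ so small that its members and their $b_l^{\pm1}$-translates all contain one fixed point and omit another. Choose $j$ large enough for all the nodes $N_i$ and $b_l^{\pm1}N_i$. Put
$$x=\bigcup\{w\in N_1^j:w\subset u\}.$$
Then $w_1\subset x\subset w_2\subset u$.

If $b_lN_1=N_1$, then $b_lx=x$. Otherwise $b_lw_1$ and $w_1$ are distinct and comparable. Inverting $b_l$ if necessary, assume $b_lw_1\subsetneq w_1$. By (N1), $w_1$ contains a side of every member of $b_lN_1^j$. Hence $b_lx\subset w_1\subset x$.

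The resulting semigroup maps $x$ into $x$ and $u^c$ into $u^c$. Its limit set therefore lies in $\partial w_2$, and the smallness criterion applies. ∎

When only finitely many $\bar N$ meet $\Omega_1$, we call the system *locally finite*. In that case, let $\bar N\ne\emptyset$ and $H=\operatorname{Stab}(N)$. Then
$$W(N):=\bigcup_{u\in\bar N}W(u)$$
is $H$-finite. If a bounded neighbourhood of $H$ contains arbitrarily large balls, then $H$ has finite index. So if $H$ has infinite index, **each side of $u^\flat$, for $u\in\bar N$, contains a deep component of $G\setminus W(N)$.**

## 6. When a proper convex subset of $S$ separates

In this section we prove $(\star)$ assuming that some $K(u)$ is a proper subset of a translate of $S$. By minimality of $d$, no such $K(u)$ is a round sphere. Hausdorff distances in this section refer to $\angle$.

For a nonempty closed subset $K$ of a round $d$-sphere $S'$, define
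$$|K|=\int_{S'}\bigl(\pi-\angle(x,K)\bigr)\,dx .$$
This depends only on the isometry type of $K$, and is continuous and strictly increasing. By compactness, for each $\varepsilon>0$ there is $\delta>0$ such that $L\subset K$ and $|K|-|L|<\delta$ imply that $L$ is $\varepsilon$-dense in $K$.

Let $m$ be the infimum of $|K(u)|$ over round cuts. Call $u$ *$\delta$-minimal* if $K(u)$ is proper and $|K(u)|<m+\delta$. A *minimizing sequence* is a sequence of round cuts with $|K(u_j)|\to m$.

**Lemma 6.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that crossing $\delta$-minimal cuts $u,v$ have $K(u),K(v)$ at Hausdorff distance at most $\varepsilon$.*

*Proof.* We may take $\varepsilon$ small. Let $S'$ be a translate of $S$ containing $K(u)$.

Suppose that $v$ splits $K(u)$. Then $E=K(v)\cap S'$ is a great hypersphere, so $K(v)$ is a hemisphere with equator $E$. The set $K(v)\setminus E$ is connected and misses $S'$, so we may assume that $K(v)\subset u^-$. By (4.1), the boundaries of $u\cap v$ and $u\cap v^c$ lie in the two convex sets $K(u)\cap v^\pm$.

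Both sets have size at least $m$, so both are $\varepsilon$-dense in $K(u)$. Hence $K(u)$ lies in the $\varepsilon$-neighbourhood of $E$. This is impossible for small $\varepsilon$ and $\delta$, because an equator has strictly smaller size than a hemisphere and $|K(u)|>|K(v)|-\delta$.

So neither cut splits the hull of the other. Choose sides with $K(u)\subset v^-$ and $K(v)\subset u^-$. Then $\partial(u\cap v)\subset K(u)\cap K(v)$. This convex set has size at least $m$, so it is $\varepsilon$-dense in both hulls. ∎

Let $\Omega_{\min}$ be the set of limits in $\Omega$ of minimizing sequences. It is closed and invariant. It is nonempty because every round cut can be translated into $\Omega_1$.

### Case 1: no minimizing sequence converging in $\Omega$ has Hausdorff-convergent hulls

Let $u_j\to u\in\Omega_{\min}$ be a minimizing sequence. If $u$ crossed a $\delta$-minimal cut for every $\delta$, Lemma 6.1 would make $(K(u_j))$ a Cauchy sequence. So $u$ is nested with all $\delta$-minimal cuts for small $\delta$. In particular, $\Omega_{\min}$ is nested.

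We apply Proposition 5.1 to $\Omega_{\min}$. If $u_0\subsetneq u\subsetneq u_1$, the approximating cuts of $u$ eventually lie between $u_0$ and $u_1$. This gives (A).

For (B), let $b_1,\dots,b_r$ fix $u$. After complementing and passing to a subsequence, assume $u_j\subset u$. There are two possibilities.

First suppose that $u$ is a limit of proper subsets belonging to $\Omega_{\min}$. Choose such subsets $v\subsetneq v'\subsetneq u$, with $v$ so close to $u$ that each $b_iv$ is comparable with $v$. After inversions, $b_iv\subset v$ for all $i$. The limit set of the generated semigroup lies in $\bar v\cap\overline{u^c}$, and (A) applies.

Otherwise there is a finite $F\subset u$, with at least three points, such that no $v\in\Omega_{\min}$ satisfies $F\subset v\subsetneq u$. By compactness, for small $\delta$, every $\delta$-minimal $v$ with $F\subset v\subset u$ contains all $b_i^{\pm1}F$. The family of such $v$ is therefore invariant under $H_0=\langle b_1,\dots,b_r\rangle$. It contains $u_j$ for large $j$. Thus $H_0F\subset u_j$ and $H_0u^c\subset u_j^c$, which gives $\Lambda(H_0)\subset\partial u_j$.

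The smallness criterion gives (B), so $(\star)$ holds.

### Case 2: some minimizing sequence converges in $\Omega$ and has $K(u_j)\to K$

Take the translates of $K$ as nodes. For $N=gK$, let $N^j$ consist of the $(1/j)$-minimal cuts whose hulls are within Hausdorff distance $1/j$ of $gK$. Condition (N2) is vacuous.

To check (N1), consider distinct translates $K',K''$. For large $j$, their families are disjoint and mutually nested by Lemma 6.1. Distinct isometric compact sets cannot contain one another, so choose $x\in K'\setminus K''$.

Let $w$ belong to the $j$th family of $K''$. For large $j$, the Tits $(1/j)$-ball about $x$ misses $K(w)$; say it lies in $w^+\setminus w^-$. If a cut $v$ in the $j$th family of $K'$ had a side in $w^c$, then $K(v)\subset w^-$ by (4.2). But $K(v)$ meets that ball. So $w$ contains a side of every such $v$, proving (N1).

By Proposition 5.2, we may assume that the system is locally finite. Let $N$ be the node $K$, let $u\in\bar N$, and put $H=\operatorname{Stab}(K)$. This subgroup has infinite index, since $G$ has no Tits-precompact orbit.

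A nonempty closed convex subset of a sphere that is not a great subsphere contains a point within $\pi/2$ of all its points. This property passes to $K$, which is isometric to a convex subset of $\mathbb S^d$. The points of $K$ with this property form a convex set of diameter at most $\pi/2$. Its circumcentre $\xi$ is fixed by $H$.

Choose deep components $B_1\subset u^\flat$ and $B_2\subset(u^c)^\flat$ of $G\setminus W(N)$. It suffices to show that one of their stabilizers is small. Suppose not. By the smallness criterion, there are finitely generated subgroups $H_i\le H_{B_i}$ and points $x_i\in\Lambda(H_i)\setminus K$.

By Lemma 2.1(b), applied to $\langle H_1,H_2\rangle$, both $x_i$ lie on Tits geodesics of length $\pi$ from $\xi$ to a common point $\xi'$. The segment $[x_i,\xi']$ misses $K$: if it contained $y\in K$, we would have $x_i\in[\xi,y]\subset K$. So $x_1$ and $x_2$ are joined by a Tits path missing $K$.

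Choose $g_i\in B_i$, and a finite connected subset of $B_i$ containing $g_i$ and its translates by the generators of $H_i$. By compactness, for large $j$ no member of $N^j$ has a wall meeting these finite sets. Since $N^j$ is $H$-invariant, each orbit $H_ig_i$ lies on one side of $v^\flat$ for every $v\in N^j$.

Take $v_j\in N^j$ converging to $u$. The limit rule gives $x_1\in\bar v_j$ and $x_2\in\overline{v_j^c}$ for large $j$. But our path from $x_1$ to $x_2$ eventually misses $K(v_j)$. This contradiction proves $(\star)$.

## 7. When no proper convex subset of $S$ separates

We may now assume:
$$\text{for every round cut }u,\text{ the hull }S_u:=K(u)\text{ is a whole translate of }S.\tag{7.1}$$

Take as nodes the classes of round cuts under the equivalence relation generated by crossing and complementation, with $N^j=N$. Two crossing cuts that are nested with $w$ lie on the same side of $w$, so (N1) holds. If $w_1\subsetneq\dots\subsetneq w_4$ have the same sphere, then $w_4\setminus w_1$ is a round cut crossing both $w_2$ and $w_3$. This gives (N2). By Proposition 5.2, we may assume that the system is locally finite.

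### 7.1. The structure of a node

**Lemma 7.1.** *If $u,v$ cross and $S_u\ne S_v$, then each splits the sphere of the other. Hence $S_u\cap S_v$ is a great hypersphere of both.*

*Proof.* If $S_v\subset u^-$, then (4.1) puts the boundaries of $u\cap v$ and $u\cap v^c$ in $S_u\cap v^+$ and $S_u\cap v^-$. Both sets are convex, and at least one is proper. This contradicts (7.1). ∎

**Lemma 7.2.** *For each node, at least one of the following holds.*

(a) *All its spheres lie in one round sphere.*

(b) *Its spheres are not all equal, and their intersection $E$ is a round $(d-1)$-sphere.*

*Proof.* Suppose that the spheres are not all equal and that (b) fails. Then $d\ge1$. Following a chain of crossings, we find two crossing pairs with spheres $(S_1,S_2)$ and $(S_1,S_3)$, such that $E_2=S_1\cap S_2$ and $E_3=S_1\cap S_3$ are distinct hyperspheres. The cut with sphere $S_3$ splits $E_2\subset S_2$. So $E'=S_2\cap S_3$ is also a hypersphere, distinct from $E_2$ and $E_3$.

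Work in the Euclidean cone over the Tits boundary, and let $F_i$ be the flat over $S_i$. The parallel set of $F_1\cap F_2$ is a convex product $(F_1\cap F_2)\times T$. It contains $F_1$ and $F_2$, and hence $F_3$, which is spanned by the cones over $E_3$ and $E'$. The projection of $F_3$ to $T$ is a plane spanned by the two distinct lines to which $F_1$ and $F_2$ project. Thus $S_1,S_2,S_3$ lie in a round $(d+1)$-sphere $\hat S$. Each is the sphere of a cut that splits $\hat S$.

Suppose that $v$ crosses a cut with sphere $S'\subset\hat S$, where $S_v\ne S'$. The $(d-1)$-sphere $S_v\cap S'$ is not contained in $S_1\cap S_2\cap S_3$, so one of our three cuts splits it. By §4, the sphere of that cut meets $S_v$ in a second hypersphere. Therefore $S_v\subset\hat S$. Induction along crossings gives (a). ∎

In case (b), following [PS2], we call the node a *wheel*, and the components of the sets $S_u\setminus E$ its *half-cuts*. Two half-cuts are equal or disjoint, because a hemisphere is the convex hull of its equator and any interior point.

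Say that a nonempty proper set $u\subset D$ is *bounded by* half-cuts $\alpha,\beta$ if $\partial u\subset E\cup\alpha\cup\beta$. By (7.1), $\partial u$ then meets both half-cuts. The complement of $E\cup\alpha\cup\beta$ is divided into the two *open sides* of $u$. Each other half-cut lies in one of them.

**Crossing rule.** *Let $u,v$ be bounded by different pairs $\{\alpha,\beta\}$ and $\{\alpha',\beta'\}$. They cross if and only if $\alpha',\beta'$ lie in opposite open sides of $u$. In that case each corner is bounded by one half-cut from each pair.*

The "if" part holds because both $\alpha'$ and $\beta'$ meet $\partial v$. Conversely, suppose that some open side of $u$ contains neither. We may assume $\beta\notin\{\alpha',\beta'\}$. Intersect that side of $u$ with the side of $v$ away from $\beta$. By (4.1), this corner has boundary in $E\cup\alpha$, so it is empty by (7.1). The last assertion follows from symmetry and (4.1).

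**Lemma 7.3.** *The half-cuts of a wheel $N$ have a cyclic order, preserved up to reversal by $\operatorname{Stab}(N)$, with the following properties. Every finite set of half-cuts extends to a cyclically ordered set $\gamma_1,\dots,\gamma_m$ with a partition*
$$D=r_1\sqcup\dots\sqcup r_m,$$
*where $r_i$ is bounded by $\gamma_i,\gamma_{i+1}$ and $\bar r_i$ meets no other $\gamma_l$. Moreover:*

(a) *If $\gamma_i,\gamma_l$ are not consecutive, the only sets bounded by them are $r_i\cup\dots\cup r_{l-1}$ and its complement.*

(b) *A set split by no member of $N$ lies in one closed sector $\bar r_i\cup\gamma_i\cup\gamma_{i+1}\cup E$.*

*Proof.* First consider any such partition, with $m\ge4$, and any $v$ bounded by $\gamma_i,\gamma_l$. By the crossing rule, $v$ is nested with each sector bounded by a different pair. That sector cannot contain a side of $v$, since its closure does not meet both $\gamma_i$ and $\gamma_l$. So it lies in a side of $v$. Two sectors meeting at a half-cut other than $\gamma_i,\gamma_l$ lie in the same side. This proves (a).

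It also shows that two pairs of half-cuts are linked in the cyclic order exactly when some set bounded by the first pair separates the second. So the orders from different partitions are compatible and invariant, up to reversal.

To construct the partitions, start with the four corners of a crossing pair with distinct spheres. Add members $v$ of $N$ one at a time, each crossing an earlier member $u$. Inductively, the half-cuts of $u$ are not consecutive, so $u$ is a union of sectors.

If $S_v=S_u$, nothing changes. Otherwise the half-cuts of $v$ lie on opposite sides of $u$. A new one lies in the open side of some $r_i$, and the other lies outside that closed sector. The crossing rule then divides $r_i$ into two sectors as required. The half-cuts of $v$ are not consecutive, being separated by those of $u$. Property (b) is preserved, because the new closed sectors are the intersections of the old one with $v^\pm$. ∎

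Fix an orientation. If both open intervals between half-cuts $\gamma,\gamma'$ are nonempty, write $O(\gamma,\gamma')$ for the open side given by (a) that contains the half-cuts in $(\gamma,\gamma')$. Disjoint intervals give disjoint open sets, and the construction is equivariant under orientation-preserving elements. The proof shows that this notation applies to the two half-cuts of every member of $N$.

### 7.2. Reduction to a product

Fix a node $N$ and a cut $u\in N$. After translating, assume $S_u=S$, and write $U=u^+\setminus S$ and $V=u^-\setminus S$. Put $H=\operatorname{Stab}(N)$.

If $H$ has infinite index, choose deep components of $G\setminus W(N)$ on the two sides of $u^\flat$. For large $R$, let $W_1$ be a component of the $R$-neighbourhood of $W(N)$ meeting both. If $H$ has finite index, take $W_1=G$.

Let $H_1$ be the stabilizer of $W_1$ in $H$. If $N$ is a wheel, replace $H_1$ by its orientation-preserving subgroup. The connected set $W_1$ is $H_1$-finite, so $H_1$ is finitely generated. Call the deep components of $G\setminus W_1$ *branches*, and write $H_B$ for the stabilizer of a branch in $H_1$.

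Since $G$ is finitely presented and $W_1$ is connected, the frontier of each complementary component is $r_0$-coarsely connected, with $r_0$ depending only on the presentation [T]. These frontiers are at distance greater than $R$ from $W(N)$. Taking $R>r_0$, each lies in one component of $G\setminus W(N)$. By the limit rule,
$$\Lambda(H_B)\text{ is split by no member of }N.\tag{7.2}$$

If $H$ has infinite index, there are branches with frontiers on both sides of $u^\flat$: follow paths to $W_1$ from very distant points of the two chosen components. Every $H_B$ then coarsely separates, so **we may assume that no $H_B$ is small**. In particular, no $\Lambda(H_B)$ lies in a round $d$-sphere. It follows that $u$ splits $\Lambda(H_1)$. This also holds when $H$ has finite index, since then $\Lambda(H_1)=Z$.

Let $C=F\times Y_1$ be given by Lemma 2.1 for $H_1$, and put $Z_1=\partial Y_1$.

**Lemma 7.4.** *The closed convex hull of $S\cap\Lambda(H_1)$ is $S$, and $\partial F\subset S\subset\partial C$.*

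*Proof.* Let $\Lambda_0=\Lambda(W(u)\cap W_1)\subset S\cap\Lambda(H_1)$. Modify $u^\flat$ outside $W_1$ by putting each complementary component on the side of its frontier. The new partition has wall contained in $W(u)\cap W_1$.

Two group elements whose orbit points are sufficiently near a point $p\in Z$ can be joined by a path whose orbit points stay near $p$. So the new partition divides $Z\setminus\Lambda_0$ into two open sets. Both are nonempty, because $u$ splits $\Lambda(H_1)$ and the partition is unchanged on $W_1$. We obtain a round cut with boundary in $\Lambda_0$. By (7.1), the hull of $\Lambda_0$ is $S$. In particular $S\subset\partial C$.

Suppose that $e\in\partial F\setminus S$. Its unique antipode $-e$ in $\partial C$ is also outside $S$. Every point of $\partial C$ lies on a Tits geodesic from $e$ to $-e$, and each such geodesic meets $S$ in a connected or empty set. So every point of $\partial C\setminus S$ is joined to $e$ or $-e$ outside $S$.

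Since $u$ splits $\partial C$, all these geodesics meet $S$. Hence $\partial C$ is Tits-compact, which forces $Z_1=\emptyset$. Then $H_1$ is virtually abelian, so branches exist, and $S$ is a great hypersphere of $\partial F$. By (7.2), the round sphere $\Lambda(H_B)$ lies in a closed hemisphere bounded by $S$, and hence in $S$. This is a contradiction. ∎

Points of $\partial C$ with Tits-precompact $H_1$-orbit lie in $\partial F$. Lemmas 7.2 and 7.4 therefore leave two possibilities: either $\partial F=S$, or $N$ is a wheel and $\partial F=E$.

Let $L_B$ be the projection of $\Lambda(H_B)\setminus\partial F$ to $Z_1$. It has at least two points. Otherwise $\Lambda(H_B)$ would lie in a hemisphere with equator $\partial F$. By Lemma 2.2 and the chain condition it would be a round sphere, hence would lie in $\partial F\subset S$.

If $\partial F=S$, then $P=U\cap Z_1$ and $Q=V\cap Z_1$ form a clopen partition. The fibres of the projection to $Z_1$ are connected and miss $S$. So (7.2) gives condition (i) of Lemma 2.4, and (ii) holds because $u$ splits $\Lambda(H_1)$. Conditions (iii) and (iv) are immediate. We obtain a coarsely separating subgroup with limit set in $S$, proving $(\star)$.

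### 7.3. Closing up a wheel

It remains to treat a wheel with $\partial F=E$. The half-cuts of $u$ are fibres of the projection to $Z_1$, and we identify them with points $\alpha,\beta\in Z_1$. By Lemma 7.4, both belong to the limit set of $H_1$ in $Z_1$. Name them so that $U=O(\alpha,\beta)$.

**A rank one element.** Choose $h_j\in H_1$ with $h_jy_0\to p\in U$. After passing to a subsequence, $h_js\to p$ for all but at most one $s\in D$. We may also assume that, for each $\gamma\in H_1\{\alpha,\beta\}$, the half-cut $h_j\gamma$ is eventually in $U$, eventually in $V$, or eventually equal to a fixed one of $\alpha,\beta$.

At most two half-cuts have the last behaviour. At most one is eventually in $V$. Indeed, given two, fix a set $r$ bounded by them. By the crossing rule, a side of $h_jr$ lies in $u^c$ for all large $j$. This is impossible, since both sides of $r$ are infinite.

All $H_1$-orbits in $Z_1$ are infinite. By Neumann's lemma, some $g\in H_1$ moves $\{\alpha,\beta\}$ off these finitely many exceptions. For large $j$, the element $h=h_jg$ satisfies $h\alpha,h\beta\in U$. By the crossing rule, $h$ maps $u^+\setminus E$ or $u^-\setminus E$ into $U$.

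The same argument applies to $V$. Lemma 2.3, applied in $Z_1$ with $K=\{\alpha,\beta\}$, gives $b\in H_1$ of rank one on $Y_1$ with $b(u^+\cap Z_1)\subset U$. Since $b$ preserves orientation, the cyclic order is
$$\dots<b^{-1}\alpha<\alpha<b\alpha<\dots<b\beta<\beta<b^{-1}\beta<\cdots .$$

**A periodic separation.** Define disjoint $b$-invariant open sets
$$P^\circ=\bigcup_{j\ge1}O(b^{-j}\alpha,b^j\alpha),\qquad Q^\circ=\bigcup_{j\ge1}O(b^j\beta,b^{-j}\beta).$$
A point outside both lies in $b^ju^+\cup b^{-j}u^-$ for every $j$, and conversely. The dynamics of $b$ therefore give $Z_1\setminus(P^\circ\cup Q^\circ)=\{b^\pm\}$. Put
$$P=(P^\circ\cap Z_1)\cup\{b^\pm\},\qquad Q=(Q^\circ\cap Z_1)\cup\{b^\pm\}.$$

We check the hypotheses of Lemma 2.4. Condition (iv) holds by construction, and (ii) holds because $\alpha\in P^\circ$ and $\beta\in Q^\circ$.

By (7.2) and Lemma 7.3(b), $\Lambda(H_B)$ cannot meet both $P^\circ$ and $Q^\circ$. The same is then true of $L_B$, since each fibre of the projection is connected and is either a half-cut or disjoint from all half-cuts. Also $L_B\not\subset\{b^\pm\}$, since $E*\{b^\pm\}$ is a round $d$-sphere. This proves (i).

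**Local invariance.** To prove (iii), let $\bar H$ be the closure of $H_1$ in $\operatorname{Isom}(Y_1)$. The space $Y_1$ is minimal, has a rank one isometry and has infinite boundary. So it is irreducible and is not a line. By Caprace–Monod [CM, Corollary 1.11], a closed group acting minimally on such a space, with finite-dimensional Tits boundary and no fixed boundary point, is totally disconnected or an almost connected simple Lie group.

The Lie case is impossible. The image of $H_1$ in $\operatorname{Isom}(\mathbb R^k\times F)\times\bar H$ is discrete. Auslander's theorem [R, Theorem 8.24] says that, modulo a closed connected solvable normal subgroup, the closure of the image of a discrete subgroup of a Lie group has solvable identity component. Apply it to the translations of $\mathbb R^k\times F$. Since the orthogonal group is compact, the identity component of $\bar H$ would be solvable.

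So $\bar H$ is totally disconnected and has arbitrarily small compact open subgroups. Choose one, $\mathcal O$, that keeps $\alpha$ and $\beta$ in the two open sides of a pair of half-cuts linking them.

Let $z\in H_1$ map into $\mathcal O$. The orbits $\langle z\rangle\alpha$ and $\langle z\rangle\beta$ lie in disjoint intervals, so $z$ preserves the induced linear order on the first orbit. If $z\alpha\ne\alpha$, that orbit is strictly monotone. The open side between $z^{-1}\alpha$ and $z\alpha$ then contains $\alpha$ and no other point of the orbit. But a sequence of positive powers of $z$ converges to the identity in $\mathcal O$, a contradiction.

Thus $z\alpha=\alpha$, and $z$ preserves the linear order on all other half-cuts. The same recurrence argument shows that $z$ fixes every $b^j\alpha$ and $b^j\beta$. Hence $z$ preserves $P$ and $Q$, proving (iii).

Lemma 2.4 gives a coarsely separating subgroup with limit set in the round $d$-sphere $E*\{b^\pm\}$. It is small. This completes the proof of $(\star)$, and of (1)⇒(3). ∎

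## 8. Proofs of the main results

### Theorem A

The implication (3)⇒(2) is the flat torus theorem.

For (2)⇒(1), let a flat $F$ coarsely separate $X$. A ray ending outside $\partial F$ eventually lies in one component of the complement of the separating neighbourhood. This component depends locally constantly on the endpoint. Given a point $x$ far from $F$, (F2) provides a ray from a point of $F$ passing near $x$. Distance to $F$ is convex, so the ray then stays in the component of $x$ and ends outside $\partial F$. Thus $\partial F$ separates $\partial X$.

For (4)⇒(3), edge groups coarsely separate, and $\mathbb Z\times\mathbb Z^j$ coarsely separates $\pi_1\Sigma\times\mathbb Z^j$.

Finally assume (3). The stabilizer of a deep component is an abelian codimension-one subgroup. Let $m\le n$ be the least Hirsch length of a virtually polycyclic codimension-one subgroup. For $m=0$ use Stallings' theorem. For $m\ge1$, the algebraic torus theorem of Dunwoody–Swenson [DS] gives three alternatives.

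- $G$ splits over a virtually polycyclic subgroup of Hirsch length $m$. This subgroup is virtually abelian by (F3).
- $G$ is virtually polycyclic. It is then virtually $\mathbb Z^{m+1}=\pi_1(T^2)\times\mathbb Z^{m-1}$.
- $G$ maps onto a non-elementary Fuchsian group with virtually polycyclic kernel of Hirsch length $m-1$. If the quotient is virtually free, $G$ splits over a subgroup of rank $m-1$. Otherwise $G$ is virtually $\pi_1\Sigma\times\mathbb Z^{m-1}$, since a normal free abelian subgroup is virtually a direct factor [BH, II.7.1].

Each alternative gives (4). ∎

### Corollaries B and C

A closed Tits geodesic of length $2\pi$ is a round circle. Under the hypotheses of Corollary B, condition (1) holds for $n=2$ and fails for $n=1$. The same is therefore true of (4), which is the assertion.

For Corollary C, coarse Alexander duality [KK1] shows that an $n$-flat coarsely separates $X$, while no flat of smaller dimension does. By Theorem A, some $\mathbb Z^m$ with $m\le n$ coarsely separates $G$. Necessarily $m=n$. ∎

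### Theorem D

The case $n=0$ is clear. Let $A\cong\mathbb Z^n$ be the given subgroup, written additively, and let $f:G'\to G$ be a quasi-isometry. We show that a generic limit of the quasiflat $f(A)$ has a separating round sphere as its limit set.

For $w\in A$, put $c_w(v)=f(w)^{-1}f(w+v)$. The closure $\mathcal C$ of these maps in $G^A$ is compact and consists of uniform quasi-isometric embeddings. The group $A$ acts on it by
$$(w\cdot c)(v)=c(w)^{-1}c(w+v).$$
Choose an ergodic invariant probability measure on $\mathcal C$, and a base point $o\in X$.

*Separation survives in the limit.* Take two deep components of the complement of a neighbourhood of $A$ in $G'$. Their stabilizers are cocompact on their frontiers. So each contains, for every $j$, a point at distance at least $j$ from $A$ and of word length at most $j+O(1)$. Apply the maps $g\mapsto f(w)^{-1}f(wg)$ and pass to limits.

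For every $c\in\mathcal C$, we obtain two sequences in $X$ whose $j$th terms are at distance $O(j)$ from $o$ and, for large $j$, at least a fixed positive multiple of $j$ from $c(A)o$. A fixed neighbourhood $W$ of $c(A)o$ separates the tails of the two sequences.

*The limit set is round.* By Kingman's theorem, for each $v\in A$ the limit
$$\|v\|=\lim_{t\to\infty}\tfrac1t\,d(o,c(tv)o)$$
exists almost surely. It is invariant under $A$, since the maps are Lipschitz, so it is almost surely constant. It extends to a norm on $\mathbb R^n$.

The Karlsson–Margulis theorem [KM] says that an integrable cocycle of CAT(0) isometries with positive drift almost surely tracks a ray sublinearly. So for almost every $c$ and every $v\ne0$ there is a ray $\gamma_v$ from $o$ with
$$d\bigl(c(tv)o,\gamma_v(t\|v\|)\bigr)=o(t).$$
Consequently $d(c(tv)o,c(tw)o)/t$ converges almost surely to the distance between $(\|v\|,\gamma_v(\infty))$ and $(\|w\|,\gamma_w(\infty))$ in the Euclidean cone over the Tits boundary. By invariance of the measure, the same quantity converges in probability to $\|v-w\|$.

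We thus obtain a positively homogeneous isometric embedding of $(\mathbb R^n,\|\cdot\|)$ into that cone. A CAT(0) normed space is Euclidean, so its directions form a round $(n-1)$-sphere $S$. Let $C_S$ be the union of the rays from $o$ to $S$. Since $c$ is Lipschitz and rational directions are dense, each of $c(A)o$ and $C_S$ lies in a sublinear neighbourhood of the other.

*The sphere separates.* A ray ending outside $S$ eventually lies in one component of $X\setminus W$, depending locally constantly on its endpoint. Let $x$ be a late term of either separated sequence. By (F2), choose a ray $\rho$ from $o$ passing near $x$. The CAT(0) inequality makes $d(\rho(t),C_S)/t$ nondecreasing. After the ray passes $x$, this ratio is bounded below by a positive constant independent of $x$.

The ray therefore remains in the component of $x$ and ends outside $S$. Using both sequences, we conclude that $S$ separates $\partial X$, and Theorem A applies.

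Abelian subgroups of CAT(0) groups are undistorted, so the last assertion of Theorem D follows from (4)⇒(3). ∎
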